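# The cohomology ring and perverse filtration of twisted Higgs moduli on $\mathbb P^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mozgovoy expressed the motive of the moduli space of $\mathcal O(\ell)$-twisted Higgs bundles on $\mathbb P^1$ through an infinite symmetric quiver. We strengthen this in three ways, for all $\ell\ge1$ and all coprime ranks and degrees. We determine the cohomology ring explicitly. We show that the quiver computes the perverse filtration of the Hitchin map, which proves the Chuang–Diaconescu–Pan formula for these spaces. Finally, we identify the cohomology of each individual quiver moduli space with a graded piece of the filtration by splitting type.

## 1. Introduction

We work over $\mathbb C$, with rational cohomology. Fix $\ell\ge 1$, $L=\mathcal O_{\mathbb P^1}(\ell)$, and coprime integers $r\geq 1$ and $d$. Let $M$ be the moduli space of stable pairs $(E,\varphi:E\to E\otimes L)$ of rank $r$ and degree $d$. It is smooth of dimension $\ell r^2+1$. The Hitchin map $h:M\to\mathbb B$ is projective, of relative dimension
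$$g=\ell\binom r2-r+1 .$$
The perverse filtration $P_kH^*(M)$ is the image of $H^*(\mathbb B,{}^p\tau_{\le k+\dim\mathbb B}Rh_*\mathbb Q)$.

### 1.1. Previous results

Let $Q$ be the quiver with vertex set $\mathbb Z$ and $\max(\ell+1-|k-k'|,0)$ arrows from $k$ to $k'$. For a finitely supported $m:\mathbb Z\to\mathbb N$, put
$$r(m)=\sum m_k,\qquad d(m)=\sum km_k,\qquad c(m)=\sum_{k>k'}m_km_{k'}\min(\ell,k-k'-1),$$
and $(q)_m=\prod_k\prod_{i=1}^{m_k}(1-q^i)$. Let $M_Q(m)$ be the moduli space of representations that are semistable for the slope $d(m)/r(m)$. Mozgovoy's theorem [Mo] states that
$$[M]=\sum_{r(m)=r,\ d(m)=d}\mathbb L^{c(m)}[M_Q(m)]. \tag{1}$$
He also proves a version for all degrees, using the Donaldson–Thomas invariants defined by
$$\sum_m\frac{\Omega_Q(m)}{\mathbb L^{1/2}-\mathbb L^{-1/2}}\prod_k z_k^{m_k}=\operatorname{Log}\sum_m\frac{\mathbb L^{\ell r(m)^2/2-c(m)}}{(\mathbb L^{-1})_m}\prod_k z_k^{m_k}.\tag{2}$$
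Here $\mathbb L^{1/2}=-q^{1/2}$, and $\operatorname{Log}$, $\operatorname{Exp}$ are the plethystic operations. His proof is combinatorial. He asks whether $M_Q(m)$ is related geometrically to the locus $M(m)\subset M$ where $E\cong\bigoplus\mathcal O(k)^{m_k}$.

The best general result since then is due to Mozgovoy and O'Gorman [MO], building on [MoS] and [Me1]. Define $\mathbb H_r(q,t)$ by
$$Z(z)=\sum_{\lambda}z^{|\lambda|}\prod_{\square\in\lambda}\frac{(-q^{a}t^{l})^{\ell+2}}{(q^a-t^{l+1})(q^{a+1}-t^l)}
=\operatorname{Exp}\frac{\sum_{r\ge1}(-1)^{\ell r}\,\mathbb H_r(q,t)\,z^r}{(q-1)(1-t)},$$
where $\lambda$ runs over partitions and $a,l$ are arm and leg lengths. Conjugating partitions shows that $\mathbb H_r(q,t)=\mathbb H_r(t,q)$.

We use two results of [MO]. The first is the count of Higgs bundles with $E$ globally generated [MO, §3], whose correction factors $f_\lambda$ equal $1$ in genus zero:
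$$Z(z)=\sum_{m:\mathbb Z_{\ge0}\to\mathbb N}(-1)^{\ell r(m)}\,\frac{q^{\ell\binom{r(m)}2-c(m)}}{(q^{-1})_m}\,t^{d(m)}\,(z/q)^{r(m)}. \tag{3}$$
The second is [MO, Theorem 1.1]. Combined with the purity of $H^*(M)$ (see [Ra, Corollary 6.4]), it says that $\mathbb H_r$ is a polynomial, that $H^{\rm odd}(M)=0$, and that
$$\sum_i\dim H^{2i}(M)\,q^{g-i}=\mathbb H_r(q,1). \tag{4}$$

Chuang, Diaconescu and Pan [CDP] predicted that the full polynomial $\mathbb H_r(q,t)$ records the perverse filtration. This is the twisted analogue of the conjecture of Hausel and Rodriguez-Villegas [HRV]. Related results are as follows.

* In rank two, Higgs cohomology rings and perverse filtrations were computed in [HT] and [dCHM].
* The proofs of $P=W$ [MaS, HMMS] describe $P$ by tautological classes, but give neither the relations nor the dimensions of the graded pieces.
* Schiffmann and Vasserot [SV] proved the pure part of the conjecture of [HRV].
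* Mellit [Me2] proposed a description of the genus-zero rings, including the twisted case, through Hilbert schemes. He also suggested the strategy of comparing a candidate ring with the known total dimension.

To my knowledge, neither the ring $H^*(M)$ nor its perverse numbers had been established in general rank, for any $\ell\ge1$.

### 1.2. New results

Take variables $x_1,\dots,x_r$ and $y_1,\dots,y_r$, with averages $\bar x$ and $\bar y$. Put
$$x_{ij}=x_i-x_j,\quad u_i=x_i-\bar x,\quad v_i=y_i-\bar y,\qquad p_k=\sum_iu_i^k,\quad \theta_k=\sum_iv_iu_i^k .$$
In any polynomial ring containing the $u_i$, let $J$ denote the ideal generated by
$$\delta_I=\prod_{i\in I,\ j\notin I}x_{ij}^{\ell},\qquad \emptyset\ne I\subsetneq[r]=\{1,\dots,r\}.$$
Let $R\subset\mathbb Q[u,v]/J$ be the subalgebra generated by all $p_k$ and $\theta_k$. Let $R_{i,j}$ be its part of degree $i$ in $u$ and degree $j$ in $v$.

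Let $\mathcal E$ be a universal bundle on $M\times\mathbb P^1$, and let $\omega$ be the point class of $\mathbb P^1$. Define $\mathbf p_k,\boldsymbol\theta_k\in H^{2k}(M)$ by
$$\operatorname{ch}(\mathcal E)\,e^{-c_1(\mathcal E)/r}=\sum_k\frac{\mathbf p_k+\omega\,\boldsymbol\theta_k}{k!}. \tag{5}$$

**Theorem A.** *The assignment $\mathbf p_k\mapsto p_k$, $\boldsymbol\theta_k\mapsto\theta_k$ defines a ring isomorphism $H^*(M)\cong R$. In particular, the ring $H^*(M)$ is bigraded and independent of $d$.*

**Theorem B.** *Under this isomorphism $P_kH^{2i}(M)=\bigoplus_{j\le k-i}R_{i,j}$, and*
$$\sum_{i,j}\dim\operatorname{Gr}^P_{i+j}H^{2i}(M)\;q^{g-i}t^j=\mathbb H_r(q,t). \tag{6}$$
*Equivalently, for every $n\ge0$,*
$$\sum_{\substack{m:\mathbb Z_{\ge0}\to\mathbb N\\ r(m)=r,\ d(m)=n}}\Omega_Q(m)=\mathbb L^{(\ell r^2+1)/2}\sum_i\dim P_{i+n}H^{2i}(M)\;\mathbb L^{-i}. \tag{7}$$

Formula (4) is the case $t=1$ of (6). Mozgovoy's formula (1) is the case $n\gg0$, $n\equiv d \pmod r$ of (7).

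Now order the $m$ with $r(m)=r$ and $d(m)=d$ by increasing $\sum k^2m_k$, breaking ties arbitrarily. The unions $M_{<m}$ and $M_{\le m}$ of the corresponding strata are open. Put
$$\Phi_m=\ker\big(H^*(M)\to H^*(M_{<m})\big)\big/\ker\big(H^*(M)\to H^*(M_{\le m})\big).$$

**Theorem C.** *There is an isomorphism $\Phi_m\cong H^{*-2c(m)}(M_Q(m))$, induced by the Gysin map of the stratum $M(m)$.*

This explains (1) term by term and gives a cohomological answer to Mozgovoy's question.

For example, if $\ell=1$ and $r=4$, then $R$ has basis $1,\theta_1,\theta_1^2,\theta_1^3,\theta_2,p_2,p_2\theta_1$. Thus $\mathbb H_4=q^3+q^2t+qt^2+t^3+qt+q+t$, which refines the Betti numbers $1,1,3,2$ found in [Mo].

**Conventions.** Put $S=\mathbb Q[x_1,\dots,x_r]$ and $W=\mathfrak S_r$. Limits and function spaces are formed degree by degree. A class in $H^k$ of a smooth quotient stack is called *pure* if it lies in the weight-$k$ part.

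## 2. Higgs bundles with fixed eigenvalues at infinity

Trivialize the fibre of $L$ at $\infty$ and fix distinct $\xi_1,\dots,\xi_r\in\mathbb C$. For any $n\in\mathbb Z$, let $\mathcal X_n$ be the stack of all Higgs bundles of rank $r$ and degree $n$ for which $\varphi(\infty)$ has eigenvalues $\xi_1,\dots,\xi_r$. No stability is imposed. Let $\mathcal L_i$ be the eigenline bundles on $\mathcal X_n$.

Put $\Lambda_n=\{b\in\mathbb Z^r:\sum b_i=n\}$. A *split point* of type $b$ is the bundle $E_b=\bigoplus\mathcal O(b_i)$ with a diagonal field $(\varphi_i)$ such that $\varphi_i(\infty)=\xi_i$. These points form a connected family, and $T=\mathbb G_m^r$ acts on each by automorphisms. So every $\alpha\in H^*(\mathcal X_n)$ has a well-defined value $\alpha(b)\in H^*(BT)=S$.

The value of $c_1(\mathcal L_i)$ is $x_i$. The values of the classes defined by (5) are $p_k$ and $\theta_k$, evaluated at $y=b$.

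Let $\varepsilon_i$ be the standard basis of $\mathbb Z^r$. For $\Sigma\subset\Lambda_n$, let $K(\Sigma)$ be the space of functions $\alpha:\Sigma\to S$ such that
$$\sum_{k=0}^s(-1)^k\binom sk\,\alpha\big(b+k(\varepsilon_i-\varepsilon_j)\big)\equiv0\pmod{x_{ij}^s} \tag{8}$$
whenever $i\neq j$, $1\le s\le\ell$, and all $s+1$ points lie in $\Sigma$. Congruences of this kind come from the work of Goresky, Kottwitz and MacPherson on affine Springer fibres [GKM]; see also [Ki].

Call $\Sigma$ *saturated* if, with each $b$, it contains all lattice points of the segments $[b,s_{ij}b]$, where $s_{ij}$ is a transposition.

**Proposition 1.** *The stack $\mathcal X_n$ is smooth. It is an increasing union of finite type open substacks $\mathcal U_\nu$ with pure cohomology, and $H^*(\mathcal X_n)\to H^*(\mathcal U_\nu)$ is onto. Taking values gives $H^*(\mathcal X_n)\cong K(\Lambda_n)$. For saturated $\Sigma$, the restriction $K(\Lambda_n)\to K(\Sigma)$ is onto.*

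*Proof.* **Smoothness.** The eigenlines define a flag $\mathcal L_1\subset\mathcal L_1\oplus\mathcal L_2\subset\cdots$ in $E_\infty$. Let $\mathfrak p$ be the sheaf of endomorphisms of $E$ preserving this flag, and let $\mathfrak n\subset\mathfrak p$ consist of those that are nilpotent at $\infty$. The deformation complex is $[\,\cdot\,,\varphi]:\mathfrak p\to\mathfrak n\otimes L$.

Since $\mathfrak n^\vee=\mathfrak p(\infty)$, the obstruction space is dual to
$$\{\psi\in H^0(\mathfrak p(-\ell-1)):[\psi,\varphi]=0\}.$$
Such a $\psi$ is nilpotent, because its characteristic coefficients are sections of negative line bundles. It commutes with $\varphi$, which generically has distinct eigenvalues. Hence $\psi=0$.

**Strata.** A bundle on $\mathbb P^1$ with a complete flag at $\infty$ is isomorphic to $E_b$ with its standard flag, for a unique $b$. The corresponding stratum of $\mathcal X_n$ is the quotient of an affine space under $H^0(\mathfrak n\otimes L)$ by the group $H^0(\mathfrak p)^\times$. This group has Levi subgroup $T$, so the stratum is smooth with cohomology $S$.

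At a split point, the normal space of the stratum has $T$-character $H^1(\mathfrak p)-H^1(\mathfrak n\otimes L)$. The diagonal summands have no $H^1$. A pair $i<j$ contributes $\mathcal O(b_i-b_j)\oplus\mathcal O(b_j-b_i-1)$ to both $\mathfrak p$ and $\mathfrak n$. So the normal Euler class is
$$\pm\prod_{i<j}x_{ij}^{\min(\ell,\lambda_{ij})},\qquad
\lambda_{ij}=\begin{cases}b_i-b_j,&b_i\ge b_j,\\ b_j-b_i-1,&b_i<b_j.\end{cases} \tag{9}$$

Choose parabolic weights $1>\eta_1>\dots>\eta_r>0$. The parabolic Harder–Narasimhan slopes of $E_b$ are the numbers $b_i+\eta_i$, and they determine $b$. Harder–Narasimhan polygons rise under specialization, so the Euclidean norm $\|b+\eta\|$ strictly increases whenever the type changes.

Enumerate $\Lambda_n$ by nondecreasing $\|b+\eta\|$. Then the union $\mathcal U_\nu$ of the first $\nu$ strata is open. All strata have even, pure cohomology, so the Gysin sequences are short exact. This gives purity and surjectivity of restriction. Taking values is injective because (9) is nonzero.

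**The congruences hold.** Fix $b,i,j,s$ as in (8), and put $c=b+s\varepsilon_i$. As $s\le\ell$, there is a diagonal field on $E_c$, with the prescribed values at $\infty$, such that $\varphi_i=\varphi_j$ at $s$ distinct finite points.

At each of these points choose a one-dimensional quotient of the fibre of $\mathcal O(c_i)\oplus\mathcal O(c_j)$. The kernel of the map from $E_c$ to the sum of these quotients is $\varphi$-invariant. This defines a morphism $[(\mathbb P^1)^s/T]\to\mathcal X_n$.

Exactly $\binom sk$ of the $T$-fixed points have type $b+k(\varepsilon_i-\varepsilon_j)$. Their tangent Euler class is $(-1)^kx_{ij}^s$, up to a sign independent of $k$. By localization, the left side of (8) equals $\pm x_{ij}^s\int_{(\mathbb P^1)^s}\alpha$. This proves (8).

**Surjectivity.** Let $\Sigma$ be saturated. Suppose $\alpha\in K(\Sigma)$ vanishes at all points of $\Sigma$ preceding a point $b\in\Sigma$. For $i<j$, the first $\lambda_{ij}$ lattice points after $b$ on the segment $[b,s_{ij}b]$ have strictly smaller $\|\cdot+\eta\|$. So (8), with $s=\min(\ell,\lambda_{ij})$, shows that $\alpha(b)$ is divisible by (9).

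Hence $\alpha(b)$ is the value of a Gysin class from the stratum $b$. Extend this class to $\mathcal X_n$, subtract its values from $\alpha$, and continue with the next point. The corrections form a finite sum on each $\mathcal U_\nu$. Thus $H^*(\mathcal X_n)\to K(\Sigma)$ is onto, which gives both remaining claims. ∎

Say that $b$ has *type* $m$ if $m_k=\#\{i:b_i=k\}$. Let $W_b$ be the stabilizer of $b$. The polynomial
$$e_b=\prod_{b_i>b_j}x_{ij}^{\min(\ell,\,b_i-b_j-1)}$$
is $W_b$-invariant of degree $c(m)$. Write $K(\Sigma)^W$ for the $W$-equivariant functions in $K(\Sigma)$.

**Lemma 2.** *Let $\Sigma$ be saturated, and order its $W$-orbits by nondecreasing $\|b\|$, breaking ties arbitrarily. The elements of $K(\Sigma)^W$ vanishing on all orbits before $Wb$ have values at $b$ that form exactly $e_bS^{W_b}$.*

*Proof.* The union $\Sigma'$ of the orbits up to and including $Wb$ is saturated. By Proposition 1 and averaging, $K(\Sigma)^W\to K(\Sigma')^W$ is onto.

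An equivariant function on $\Sigma'$ supported on $Wb$ is given by its value $f\in S^{W_b}$ at $b$. It suffices to check (8) on lines through $b$. The line in direction $\varepsilon_i-\varepsilon_j$ meets $\Sigma'$ in the segment $[b,s_{ij}b]$.

Suppose $k=b_i-b_j>0$. The conditions with $s<k$ say that $x_{ij}^{\min(\ell,k-1)}$ divides $f$. If $k\le\ell$, there is one more condition, namely $x_{ij}^k\mid f+(-1)^ks_{ij}f$. For $f=x_{ij}^{k-1}f_1$ this reads $x_{ij}\mid f_1-s_{ij}f_1$, which always holds. ∎

## 3. Restriction to the stable locus

Let $\mathcal X^s\subset\mathcal X_d$ be the stable locus. Then $\mathcal X^s=N\times B\mathbb G_m$, where $N\subset M$ is a smooth closed subvariety.

**Lemma 3.** *If $\alpha\in H^*(\mathcal X_d)$ vanishes on $\mathcal X^s$, then $\alpha(b)\in J$ for all $b\in\Lambda_d$.*

*Proof.* Fix $b$. For each nonempty $I\subsetneq[r]$, each $i\in I$ and each $j\notin I$, choose $\ell$ consecutive points $b'$ on the line $b+\mathbb Z(\varepsilon_i-\varepsilon_j)$ such that
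$$\sum_{k\in I}b'_k<|I|d/r .$$
Take $\mathcal U=\mathcal U_\nu$ containing the strata of $b$ and of all the chosen points.

Let $Y_I\subset\mathcal U$ be the locus of Higgs bundles having an invariant subsheaf of rank $|I|$ and slope $>d/r$, whose Higgs field has eigenvalues $\{\xi_i\}_{i\in I}$ at $\infty$. Only finitely many degrees of such subsheaves occur, so $Y_I$ is closed by properness of relative Quot schemes. The unstable locus of $\mathcal U$ is $\bigcup_I Y_I$.

At a split point of type $b'$, such a subsheaf is contained in $\bigoplus_{k\in I}\mathcal O(b'_k)$. Hence the split points chosen for $I$ lie outside $Y_I$.

For closed $Y,Y'\subset\mathcal U$ there is an exact sequence
$$H^k_Y(\mathcal U)\oplus H^k_{Y'}(\mathcal U)\to H^k_{Y\cup Y'}(\mathcal U)\to H^{k+1}_{Y\cap Y'}(\mathcal U).$$
Its last term has weights $\ge k+1$, because $\mathcal U$ is smooth. The class $\alpha|_{\mathcal U}$ is pure and supported on $\bigcup Y_I$. By strictness of the weight filtration, it follows that $\alpha|_{\mathcal U}=\sum_I\alpha_I$ with $\alpha_I$ supported on $Y_I$.

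Extend each $\alpha_I$ to $\mathcal X_d$. For $i\in I$ and $j\notin I$, it vanishes at $\ell$ consecutive points of $b+\mathbb Z(\varepsilon_i-\varepsilon_j)$. The recurrence (8) with $s=\ell$ then gives $\alpha_I\equiv0 \pmod{x_{ij}^\ell}$ on the whole line. Therefore $\delta_I$ divides $\alpha_I(b)$. ∎

The next lemma uses the diagonal argument of Ellingsrud–Strømme, Beauville and Markman [Mar]. See [LL] for a related application.

**Lemma 4.** *The image of $H^*(\mathcal X_d)\to H^*(\mathcal X^s)$ is generated by the classes $c_1(\mathcal L_i)$ and $\boldsymbol\theta_k$.*

*Proof.* The image is pure. Normalize the universal family on $N$ so that $\mathcal L_1$ is trivial there. On $\mathcal X^s$, the class $c_1(\mathcal L_1)$ then generates the factor $H^*(B\mathbb G_m)$. So it suffices to show that every pure class on $N$ is a polynomial in the $c_1(\mathcal L_i)$ and the Künneth components of $\operatorname{ch}\mathcal E$.

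Let $Y$ be the blow-up of the Hirzebruch surface compactifying $\operatorname{Tot}L$ at the points $\xi_i\in L_\infty$. Denote the exceptional curves by $D_i$. Let $Y^\circ$ be the complement of the section at infinity and of the strict transform of the fibre over $\infty$.

The spectral curve of a point of $N$ is smooth and transverse to the fibre at each $\xi_i$. It therefore lifts isomorphically to a curve in $Y^\circ$ of class $\beta=r\sigma-\sum D_i$, where $\sigma$ is the pullback of the class of the zero section. Conversely, a curve of class $\beta$ in $Y^\circ$ meets each $D_i$ once transversally, so it maps isomorphically to its image.

Choose an ample divisor $H$ with $H\cdot D_i$ independent of $i$. Every complete curve in $Y^\circ$ has class $s\sigma-\sum n_iD_i$ with $\sum n_i=s$, so its $H$-degree is proportional to $s$. Thus $H$-stability of spectral sheaves agrees with Higgs stability.

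Tensoring by a suitable $\mathcal O(k)$, we may assume that $d+r$ is coprime to $H\cdot\beta$. Then $N$ is open in the fine projective moduli space of stable sheaves on $Y$ of class $\beta$ and Euler characteristic $d+r$. Let $\widetilde N$ be a resolution of the closure of $N$ that is an isomorphism over $N$.

For $(F',F)\in\widetilde N\times N$, stability shows that $\operatorname{Hom}(F',F)\neq0$ exactly on the diagonal $\Gamma\cong N$. Moreover, $K_Y^{-1}|_{Y^\circ}$ is the pullback of $\mathcal O(\ell+1)$. So $F\otimes K_Y^{-1}$ is stable of larger slope than $F'$, and
$$\operatorname{Ext}^2(F',F)=\operatorname{Hom}(F\otimes K_Y^{-1},F')^*=0 .$$
Hence $\dim N=\beta^2+1$. Also, the relative $R\mathrm{Hom}$ is represented by a map of vector bundles $V^0\to V^1$ with $\operatorname{rk}V^1-\operatorname{rk}V^0=\beta^2$.

This map fails to be injective exactly on $\Gamma$, which has the expected codimension. By Porteous' formula, $c_{\dim N}(V^1-V^0)$ is a positive combination of the components of $\Gamma$. Using it as a correspondence, we see that the image of $H^*(\widetilde N)\to H^*(N)$ lies in the span of its Künneth factors on $N$. That image is the pure part of $H^*(N)$.

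By Grothendieck–Riemann–Roch, these factors are polynomials in the components of $\operatorname{ch}R\mathrm{pr}_{N*}(\mathcal F\otimes\kappa)$. Here $\mathcal F$ is the universal sheaf on $N\times Y$, and $\kappa\in K_0(Y)_{\mathbb Q}\cong H^*(Y)$. The group $K_0(Y)_{\mathbb Q}$ is spanned by $\mathcal O_Y$, the $\mathcal O_{D_i}$, and sheaves supported outside $Y^\circ$. These give $R\mathrm{pr}_{N*}\mathcal E$, $\mathcal L_i$ and $0$, respectively. ∎

## 4. A freeness theorem

For a finite set $B$ of indices, define
$$A_B=\big\{f\in\mathbb Q[x_i,y_i:i\in B]\ :\ x_{ij}^s\text{ divides }(\partial_{y_i}-\partial_{y_j})^sf\ \text{ for all } i\ne j,\ 1\le s\le\ell\big\}.$$
By the Leibniz rule, $A_B$ is a bigraded algebra containing the $x_i$. With $\Delta_B=\prod_{i<j\text{ in }B}x_{ij}$, put
$$G_B=\Delta_B^{-\ell}A_B\ \subset\ O_B=\Delta_B^{-\ell}\,\mathbb Q[x_i,y_i:i\in B].$$

For a set partition $\pi$, put $G_\pi=\bigotimes_{B\in\pi}G_B$, viewed as a space of rational functions. Write $\rho\le\pi$ if $\rho$ refines $\pi$, and put $G_{<\pi}=\sum_{\rho<\pi}G_\rho$. We identify $B$ with its one-block partition, and we use the same notation for $O$. Note that $O_{<[r]}=\Delta_{[r]}^{-\ell}J$.

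The following is an analogue of Efimov's freeness theorem [Ef] and of the partial fraction decomposition of Brion and Vergne [BV].

**Proposition 5.** *Put $\overline G_B=G_B/G_{<B}$.*

1. *We have $G_{[r]}\cap O_{<[r]}=G_{<[r]}$.*
2. *There is a bigraded $W$-equivariant isomorphism $G_{[r]}\cong\bigoplus_\pi\bigotimes_{B\in\pi}\overline G_B$.*

*Proof.* Let $\delta_\pi$ be the product of $x_{ij}^\ell$ over the pairs $i<j$ lying in different blocks of $\pi$. We use three facts.

(a) If $\rho\le\pi$, then $G_\rho\subset G_\pi$ and $O_\rho\subset O_\pi$. Indeed, the conditions defining $A_B$ are linear over the $x_i$, and any multiple of $x_{ij}^\ell$ satisfies those for the pair $i,j$.

(b) We have $\delta_\pi G_\rho\subset G_{\pi\wedge\rho}$ and $\delta_\pi O_\rho\subset O_{\pi\wedge\rho}$, where $\pi\wedge\rho$ is the common refinement. Indeed, $\delta_\pi$ cancels the denominators joining different blocks of $\pi$.

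(c) Multiplication by $\delta_\pi$ is injective on $G_\pi/G_{<\pi}$ and on $O_\pi/(G_\pi+O_{<\pi})$.

To prove (c), let $i\in B\in\pi$ and $j\notin B$. The operator $D=\sum_{k\in B}\partial_{x_k}$ kills all differences within blocks of $\pi$. So it preserves $G_\rho$ and $O_\rho$ for every $\rho\le\pi$, and it acts on them locally nilpotently. Also $[D,x_{ij}]=1$. Suppose $f\ne0$ lies in one of the two quotients and $x_{ij}f=0$. Take $n\ge1$ minimal with $D^nf=0$. Then $0=D^n(x_{ij}f)=nD^{n-1}f$, a contradiction.

*Proof of 1.* Let $\Pi$ be a set of partitions closed under refinement. We show by induction on $|\Pi|$ that
$$G_{[r]}\cap\sum_{\rho\in\Pi}O_\rho=\sum_{\rho\in\Pi}G_\rho .$$
Let $f=\sum_{\rho\in\Pi}f_\rho$ lie in the left side, with $f_\rho\in O_\rho$, and let $\pi$ be maximal in $\Pi$. By (b), $\delta_\pi f_\pi\in G_\pi+O_{<\pi}$. By (c), $f_\pi\in f'+O_{<\pi}$ for some $f'\in G_\pi$. Now apply the induction hypothesis to $f-f'$ and $\Pi\setminus\{\pi\}$.

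*Proof of 2.* Choose bigraded complements $G_B=U_B\oplus G_{<B}$, compatibly with all bijections of index sets. This is possible by complete reducibility. Put $U_\pi=\bigotimes_{B\in\pi}U_B$. Then $G_\pi=U_\pi\oplus G_{<\pi}$, so the $U_\pi$ span $G_{[r]}$.

Suppose $\sum f_\rho=0$ with $f_\rho\in U_\rho$ not all zero. Let $\pi$ be maximal with $f_\pi\ne0$. Then $\delta_\pi f_\pi\in G_{<\pi}$ by (b), so $f_\pi\in G_{<\pi}$ by (c). This is a contradiction. ∎

Write $A=A_{[r]}$ and $A^0=A\cap\mathbb Q[u,v]$. The defining conditions do not involve $\bar x$ or $\bar y$, so $A=A^0[\bar x,\bar y]$. Define
$$R'=\big(A^0/(A^0\cap J)\big)^W .$$

**Proposition 6.** *We have $\sum_{i,j}\dim R'_{i,j}\,q^{g-i}t^j=\mathbb H_r(q,t)$.*

*Proof.* Let $\operatorname{hs}$ denote the Hilbert series in which $x_i$ has weight $q^{-1}$ and $y_i$ has weight $t$.

Write a polynomial of degree $n$ in $y$ as
$$\sum_{b\in\Sigma_n}\alpha(b)\prod_i\frac{y_i^{b_i}}{b_i!},\qquad \Sigma_n=\Lambda_n\cap\mathbb N^r .$$
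The operator $\partial_{y_i}$ shifts the argument of $\alpha$ by $\varepsilon_i$. So the conditions defining $A$ are exactly the conditions (8) on $\Sigma_n$. Thus $A\cong\bigoplus_{n\geq 0}K(\Sigma_n)$, equivariantly for $W$.

Each $\Sigma_n$ is saturated, so Lemma 2 gives
$$\operatorname{hs}A^W=\sum_{m:\mathbb Z_{\ge0}\to\mathbb N,\ r(m)=r}\frac{q^{-c(m)}t^{d(m)}}{(q^{-1})_m}.$$
Let a superscript $\chi$ denote the $\operatorname{sgn}^\ell$-isotypic part. Since $G_{[r]}^\chi=\Delta_{[r]}^{-\ell}A^W$, formula (3) becomes
$$Z(z)=1+\sum_{r\ge1}(-1)^{\ell r}\operatorname{hs}(G_{[r]}^\chi)\,(z/q)^r .$$

The character $\operatorname{sgn}^\ell$ takes the value $(-1)^{\ell s}$ on the exchange of two blocks of size $s$. So Proposition 5(2) identifies $\mathbb Q\oplus\bigoplus_rG_{[r]}^\chi$, as a graded space, with the free supercommutative algebra on the spaces $\overline G_{[s]}^{\,\chi}$, placed in parity $\ell s$. Hence
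$$Z(z)=\operatorname{Exp}\sum_{r\ge1}(-1)^{\ell r}\operatorname{hs}(\overline G_{[r]}^{\,\chi})\,(z/q)^r .$$
By Proposition 5(1), $\overline G_{[r]}^{\,\chi}=\Delta_{[r]}^{-\ell}R'[\bar x,\bar y]$. Therefore
$$q^{-r}\operatorname{hs}\overline G_{[r]}^{\,\chi}=\frac{q^{\ell\binom r2-r}\operatorname{hs}R'}{(1-q^{-1})(1-t)}=\frac{q^g\operatorname{hs}R'}{(q-1)(1-t)} .$$
Comparing with the definition of $\mathbb H_r$ finishes the proof. ∎

## 5. Proof of Theorem A

A polynomial $f\in A^0[\bar x]$ defines a function $b\mapsto f(x,b)$ on $\Lambda_d$. This function satisfies (8), because the difference operator $e^{\partial}-1$ is a multiple of $\partial=\partial_{y_i}-\partial_{y_j}$. By Proposition 1, $f$ therefore defines a class in $H^*(\mathcal X_d)$.

The polynomials $x_i,p_k,\theta_k$ lie in $A^0[\bar x]$, and they give the classes $c_1(\mathcal L_i),\mathbf p_k,\boldsymbol\theta_k$. The values of $v$ at the points of $\Lambda_d$ are Zariski dense in $\{\sum v_i=0\}$. So Lemma 3 yields:

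$(*)$ *If $f\in A^0[\bar x]$ vanishes in $H^*(\mathcal X^s)$, then $f\in J$.*

We first show that $R=R'$. The inclusion $R\subset R'$ is clear. Conversely, let $f\in(A^0)^W$. By Lemma 4 and $(*)$, $f$ is congruent modulo $J$ to a polynomial in the $x_i$ and $\theta_k$. Set $\bar x=0$ and average over $W$. Since the $\theta_k$ are invariant, the result is a polynomial in the $p_k$ and $\theta_k$. So $R'\subset R$.

Let $H_{\rm taut}\subset H^*(M)$ be the subring generated by the $\mathbf p_k$ and $\boldsymbol\theta_k$. A polynomial in these classes that vanishes on $M$ also vanishes on $\mathcal X^s$. By $(*)$, the assignment in Theorem A therefore defines a surjection $H_{\rm taut}\to R$.

By Proposition 6 and (4),
$$\dim R=\mathbb H_r(1,1)=\dim H^*(M).$$
Hence $H_{\rm taut}=H^*(M)$, and the surjection is an isomorphism. ∎

## 6. Proof of Theorem B

Write $L=\omega_{\mathbb P^1}(D)$ with $D$ reduced. Let $M^{\rm par}$ be the moduli space of stable $L$-twisted Higgs bundles with a $\varphi$-invariant complete flag at each point of $D$. We take generic weights and impose no condition on eigenvalues.

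We use the following part of the parabolic $P=C$ theorem of Hausel, Mellit, Minets and Schiffmann.

**Theorem** ([HMMS]). *On $M^{\rm par}$, a product of Künneth components of the normalized Chern characters $\operatorname{ch}_{k_1},\dots,\operatorname{ch}_{k_s}$ of the universal bundle lies in $P_{k_1+\dots+k_s}$, where $P$ is indexed from $0$.*

Choose the weights small. Since $\gcd(r,d)=1$, parabolic stability is then stability of the underlying Higgs bundle. Forgetting the flags gives a projective surjection $\pi:M^{\rm par}\to M$ between smooth varieties of the same dimension.

The trace map shows that $\mathbb Q_M$ is a direct summand of $R\pi_*\mathbb Q$. The parabolic Hitchin base is finite over $\mathbb B$, and finite pushforward is perverse $t$-exact. Hence
$$P_kH^*(M)=(\pi^*)^{-1}P_kH^*(M^{\rm par}).$$

Put $C_k=\bigoplus_{i+j\le k}R_{i,j}\subset H^*(M)$. The class $\mathbf p_k$ has bidegree $(k,0)$ and comes from $\operatorname{ch}_k$. The class $\boldsymbol\theta_k$ has bidegree $(k,1)$ and comes from $\operatorname{ch}_{k+1}$. So the cited theorem gives $C_k\subset P_k$.

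Equality follows by the symmetry argument used in [MaS]. By Proposition 6,
$$\sum_k\dim(C_k/C_{k-1})\,t^{k-g}=\mathbb H_r(t^{-1},t),$$
which is invariant under $t\mapsto t^{-1}$. Thus $\dim C_k+\dim C_{2g-1-k}=\dim H^*(M)$. Relative hard Lefschetz gives the same identity for $P$. Together with $C\subset P$, this forces $C=P$. Formula (6) is now Proposition 6.

To obtain (7), substitute $z_k=zt^k$ for $k\ge0$ and $z_k=0$ for $k<0$ in (2). By (3), the right side becomes $\operatorname{Log}Z(q^{(\ell+2)/2}z)$. Therefore
$$\sum_{m:\mathbb Z_{\ge0}\to\mathbb N,\ r(m)=r}\Omega_Q(m)\,t^{d(m)}=\mathbb L^{((\ell+2)r-1)/2}\,\frac{\mathbb H_r(\mathbb L,t)}{1-t}.$$
Since $((\ell+2)r-1)/2+g=(\ell r^2+1)/2$, comparing coefficients of $t^n$ shows that (6) and (7) are equivalent. ∎

## 7. Proof of Theorem C

Let $b\in\Lambda_d$ have type $m$. The stack of all $m$-dimensional representations of $Q$ has cohomology $S^{W_b}$. For a decomposition $m=m'+m''$, the Hall product is
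$$f'*f''=\sum_{I}f'(x_I)\,f''(x_{I^c})\prod_{i\in I,\ j\notin I}x_{ji}^{\,n_{ij}}.$$
Here $I$ runs over the subsets for which $b|_I$ has type $m'$. The exponent is $n_{ij}=\ell$ if $b_i=b_j$, and $n_{ij}=\max(\ell+1-|b_i-b_j|,0)$ otherwise.

Franzen and Reineke [FR] proved that the cohomology of the semistable locus is the quotient of $S^{W_b}$ by the span of those products for which $m'$ has larger slope than $m''$. In our coprime situation this cohomology is $H^*(M_Q(m))[\bar x]$.

**Step 1: the stack of all Higgs bundles.** Let $\mathcal H$ be the stack of all Higgs bundles of rank $r$ and degree $d$. Its stable locus is $\mathcal M=M\times B\mathbb G_m$, and $H^*(\mathcal M)=H^*(M)[\bar x]$ with $\bar x=c_1(\mathcal E_\infty)/r$.

The stratum $\mathcal H(m)=[\operatorname{Hom}(E_b,E_b\otimes L)/\operatorname{Aut}E_b]$ is smooth of dimension $\ell r^2-c(m)$. Its cohomology $S^{W_b}$ is even. Hence the limit of Borel–Moore groups
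$$\mathbf H^*=\varprojlim_m H^{BM}_{2\ell r^2-*}(\mathcal H_{\le m})$$
has a complete filtration whose $m$-th graded piece is $S^{W_b}$, shifted by $2c(m)$.

Let $\mathcal H^\circ\subset\mathcal H$ be the open substack where $\varphi(\infty)$ has distinct eigenvalues. It is smooth of dimension $\ell r^2$, by the obstruction argument of Proposition 1. So elements of $\mathbf H^*$ restrict to cohomology classes on $\mathcal H^\circ\cup\mathcal M$, and hence on $\mathcal X_d$.

Their values are $W$-equivariant, because the diagonal fields with distinct values at $\infty$ form a connected family. A class with leading term $f\in S^{W_b}$ vanishes on the earlier orbits. Its value at $b$ is $\pm e_bf$, because the normal character of the stratum is $H^1(\mathcal End\,E_b)-H^1(\mathcal End\,E_b\otimes L)$. By Lemma 2, we obtain a filtered isomorphism
$$\mathbf H^*\cong K(\Lambda_d)^W .$$

**Step 2: the map $\gamma_m:S^{W_b}\to\Phi_m[\bar x]$ induced by restriction to $\mathcal M$ is onto.** Take a class on $\mathcal M$ that vanishes on $\mathcal M_{<m}$. It is pure, so its restriction to $\mathcal M_{\le m}$ is the Gysin image of a pure class on $\mathcal M(m)$. Pure classes extend from the open substack $\mathcal M(m)$ to the smooth stack $\mathcal H(m)$. This proves surjectivity.

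**Step 3: $\gamma_m$ kills Hall products.** Let $m=m'+m''$ with both parts nonzero, and choose $b',b''$ of these types. Given $f'$ and $f''$, Lemma 2 provides equivariant functions $\alpha',\alpha''$ satisfying (8), with
$$\alpha'(b')=e_{b'}f',\qquad \alpha''(b'')=e_{b''}f''.$$
By placing the orbits of $b'$ and $b''$ last among ties, we arrange that each function vanishes on all other orbits of smaller or equal norm.

For $c\in\Lambda_d$ put
$$\alpha(c)=\sum_I\delta_I\;\alpha'(c|_I)\,\alpha''(c|_{I^c}).$$
The sum is over $I$ with $|I|=r(m')$ and $\sum_{i\in I}c_i=d(m')$, and the two factors use the variables $x_I$ and $x_{I^c}$.

Each summand, extended by zero, satisfies (8). For pairs $i,j$ on the same side of $I$ this is inherited from $\alpha'$ or $\alpha''$. For the other pairs it follows from $x_{ij}^\ell\mid\delta_I$. So $\alpha\in K(\Lambda_d)^W=\mathbf H^*$.

The function $\alpha$ is supported on $Wb$ and on points of larger norm. For $k\ge1$ we have $\ell-\min(\ell,k-1)=\max(\ell+1-k,0)$, and therefore
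$$\alpha(b)=\pm\, e_b\,(f'*f'').$$
Thus $\alpha$ has leading term $\pm f'*f''$.

By Theorem A, $\alpha|_{\mathcal M}$ is represented by a polynomial $\tau$ in the $p_k$, $\theta_k$ and $\bar x$. By Lemma 3, all values of $\tau-\alpha$ lie in $J$. All values of $\alpha$ lie in $J$ by construction. So $\tau\in J$, and Theorem A gives $\alpha|_{\mathcal M}=0$. Hence $\gamma_m(f'*f'')=0$.

**Step 4: conclusion.** By Steps 2 and 3 and [FR], $\gamma_m$ induces a $\mathbb Q[\bar x]$-linear surjection $H^*(M_Q(m))[\bar x]\to\Phi_m[\bar x]$. Reducing modulo $\bar x$ gives a surjection
$$H^{*-2c(m)}(M_Q(m))\to\Phi_m .$$
All these cohomology groups are even, so taking Euler characteristics in (1) gives
$$\sum_m\dim H^*(M_Q(m))=\dim H^*(M)=\sum_m\dim\Phi_m .$$
Hence every one of the surjections is an isomorphism. ∎
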